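\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\OO}{\mathcal O}
\newcommand{\NN}{\mathcal N}
\newcommand{\LL}{\mathcal L}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ov}{\overline}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}
\newtheorem{facts}[thm]{Facts}
\newtheorem{rmk}[thm]{Remark}

\begin{document}
\title{Patching Local Resolutions in Arbitrary Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a patching theorem for resolutions of excellent schemes of any dimension $d$ and any characteristic. Its hypotheses are resolution, embedded resolution and weak factorization in dimension $d-1$. Under them, a $d$-dimensional scheme has a resolution that preserves the regular locus as soon as each of its local rings can be resolved in the weak sense. The local resolutions may change the regular locus and need not be compatible with one another. As a consequence, Zariski's reduction of resolution to local uniformization and principalization extends from dimension three to all dimensions. For $d=4$, the only hypothesis of the patching theorem that is not in the literature is weak factorization for threefolds.
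\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Historical Overview}

A local uniformization theorem provides good charts, and one would like to assemble them into a good model. For smooth rigid-analytic spaces, Temkin \cite{Tem17} and Zavyalov \cite{Zav} construct semi-stable and polystable charts after an alteration. These serve as a local replacement for the polystable reduction conjecture of \cite{ALPT}. Two separate obstacles lie between such theorems and the conjecture: one has to remove the alteration, and one has to glue. This paper is about the second obstacle, for regular models with normal crossings over a noetherian base.

The gluing problem goes back to Zariski \cite{Zar}, who solved it for threefolds. He used local uniformization, principalization on regular threefolds, and the fact that a proper birational morphism of regular surfaces is a composition of point blow-ups. His argument was axiomatized by Piltant \cite{Pil}, and it is a step in the resolution of excellent threefolds by Cossart and Piltant \cite{CP}. It does not extend to dimension four, because birational morphisms of regular threefolds need not factor into blow-ups with regular centers \cite{Sha}. We know of no patching theorem in dimension at least four.

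A related problem is control of the regular locus. The methods that grew out of alterations, such as those of Abramovich--de Jong \cite{AdJ} and Bogomolov--Pantev \cite{BP}, give \emph{weak} resolutions, which may modify regular points. Temkin \cite{Tem08} showed that resolution is a local problem provided that the local resolutions do not modify regular points. That argument does not apply to weak resolutions.

In higher dimension the expected substitute for the factorization theorem for surfaces is \emph{weak factorization}, in which blow-ups and blow-downs may occur in any order. In characteristic $0$ it is deduced from canonical resolution \cite{AKMW,Wlo,AT}. Here we use it in the opposite direction. For recent work on resolution in large characteristic we refer to \cite{PS}; our arguments make no assumption on the characteristic.

\subsection{Our results}

By a \emph{resolution} of an integral scheme $X$ we mean a proper birational morphism $Y\to X$ with $Y$ regular, together with an snc divisor $B\subset Y$ such that $Y\setminus B\to X$ is an open immersion. We call $X$ \emph{resolvable} if every non-zero ideal becomes monomial on some resolution (Definition~\ref{def-res}). Nothing is required over the regular locus of $X$.

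We write $(\mathrm R_n)$, $(\mathrm E_n)$ and $(\mathrm F_n)$ for resolvability, embedded resolution and weak factorization on schemes of dimension at most $n$. The precise statements are in Definition~\ref{def-hyp}.

\begin{thm}\label{intro-1} (Theorem~\ref{global} and Corollary~\ref{equiv})
Assume $(\mathrm R_{d-1})$, $(\mathrm E_{d-1})$ and $(\mathrm F_{d-1})$. Let $X$ be an integral excellent scheme of dimension at most $d$ whose local rings are resolvable. Then:
\begin{itemize}
\item $X$ is resolvable.
\item Every resolution of a non-empty open subset of $X$ extends to a resolution of $X$.
\item For every closed $Z\subsetneq X$, there is a resolution on which the preimage of $Z$ lies in the boundary, and which is an isomorphism wherever $(X,Z)$ is already an snc pair.
\end{itemize}
\end{thm}

So resolvability is a local property, and weak resolution implies strong resolution. Zariski's theorem then generalizes as follows.

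\begin{thm}\label{intro-2} (Theorem~\ref{patching})
Assume $(\mathrm E_{d-1})$ and $(\mathrm F_{d-1})$. The following are equivalent.
\begin{enumerate}
\item Local uniformization holds in dimension at most $d$, and regular local schemes of dimension at most $d$ are resolvable.
\item Every integral excellent scheme of dimension at most $d$ satisfies the conclusions of Theorem~\ref{intro-1}.
\end{enumerate}
\end{thm}

The second half of (1) is a weak form of principalization: the modification is not required to be a sequence of blow-ups. Over a discrete valuation ring we obtain the following local-to-global statement for models.

\begin{cor}\label{intro-3} (Corollary~\ref{dvr})
Assume $(\mathrm R_{d-1})$, $(\mathrm E_{d-1})$ and $(\mathrm F_{d-1})$. Let $X$ be an integral scheme of dimension at most $d$, flat and of finite type over an excellent discrete valuation ring, with smooth generic fiber. If $X$ is covered by resolvable open subsets, then some modification of $X$ with the same generic fiber is regular and has snc reduced special fiber.
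\end{cor}

\begin{rmk}\label{limits}
These results are implications, and we prove neither resolution of singularities nor the polystable reduction conjecture. The hypotheses $(\mathrm R_3)$ and $(\mathrm E_3)$ are theorems \cite{CP,CJS}. Thus for $d=4$ the only standing hypothesis is $(\mathrm F_3)$, for which we know no published proof in positive or mixed characteristic. Our resolutions are proper, and we do not claim that they are projective.
\end{rmk}

\subsection{Ideas of the main proofs}

Let $S$ be local of dimension $d$, with punctured spectrum $U$. A resolution of $S$ restricts to \emph{some} resolution of $U$, and we want to prescribe which one. Since $\dim U\le d-1$, any two choices are linked by blow-ups and blow-downs. We show that the property of extending over $S$ survives both moves. Blow-downs are the difficult ones, because the closure of an exceptional divisor has no reason to be contractible. The steps are the following.

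\begin{itemize}
\item We build a thin regular tube around the closure of any center. This uses only resolution of the center, whose dimension is smaller.
\item We show that a sufficiently thin tube around a divisor is determined by the closure of the divisor and its conormal bundle. So a tube can be cut out of one model and replaced by a piece of another.
\item We use this surgery to change the closure of a boundary divisor without changing anything over $U$. This is a second application of weak factorization, now to the divisor itself.
\item We make the closure of an exceptional divisor into a projective bundle and contract it. Blow-ups reduce to blow-downs in dimension $d-1$.
\end{itemize}

The tubes are N\'eron dilatations, as in \cite[Chapter 3]{BLR}. The final noetherian induction is that of \cite{Tem08}, and the use of quasi-compactness in Section~\ref{sec-patch} is Zariski's.

\section{Terminology}

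We fix a class of separated noetherian excellent schemes that is stable under localization at a point and under passing to separated schemes of finite type. For example, one may take the class generated by a field or by an excellent discrete valuation ring. All schemes and all hypotheses refer to this class. The one exception is that the partial extensions of Definition~\ref{def-ext} may be non-separated.

\begin{defn}
An \emph{snc pair} $(M,D)$ is a regular integral scheme $M$ with a reduced divisor $D$ that is defined, in each local ring of $M$, by a product of distinct members of a regular system of parameters.

A \emph{center} of $(M,D)$ is an integral closed subscheme $C\neq M$ such that at each point of $C$ this system can be chosen so that some of its members define $C$. The \emph{blow-up of $(M,D)$ in $C$} is the blow-up of $M$ in $C$, with the preimage of $D\cup C$ as boundary. If $C$ is a divisor, this only adds $C$ to the boundary.

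We write $D_C$ for the trace on $C$ of those components of $D$ that do not contain $C$. Then $(C,D_C)$ is an snc pair.
\end{defn}

\begin{defn}\label{def-res}
A \emph{resolution} of an integral scheme $X$ is an snc pair $(Y,B)$ with a proper birational morphism $Y\to X$ whose restriction to $Y\setminus B$ is an open immersion. The scheme $X$ is \emph{resolvable} if for every non-zero ideal $I\subset\OO_X$ there is a resolution such that $I\OO_Y$ is invertible and its zero locus lies in $B$.
\end{defn}

For an open subset $V$ of a scheme, a \emph{$V$-admissible blow-up} is the blow-up of an ideal that is trivial on $V$. The facts that we use about such blow-ups are listed in Appendix~\ref{app}.

\begin{defn}\label{def-hyp}
We consider the following statements.
\begin{itemize}
\item[$(\mathrm R_n)$] Every integral scheme of dimension at most $n$ is resolvable.

\item[$(\mathrm E_n)$] Let $(M,D)$ be an snc pair of dimension at most $n$, and let $W\subsetneq M$ be closed. There is a sequence of blow-ups of $(M,D)$, in centers lying over $W$, after which the preimage of $W$ lies in the boundary.

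\item[$(\mathrm F_n)$] Let $(M,D)$ and $(M',D')$ be snc pairs of dimension at most $n$, proper over a common base, with a common dense open subscheme $V$. Suppose that $D\cap V=D'\cap V$, and that both complements of $V$ are unions of boundary components. Then there are snc pairs
\[
(M,D)=(M_0,D_0),\ (M_1,D_1),\ \dots,\ (M_r,D_r)=(M',D'),
\]
all containing $V$, such that of any two consecutive ones, one is the blow-up of the other in a center disjoint from $V$. Moreover, for some $k$, the scheme $M_i$ is a $V$-admissible blow-up of $M$ if $i\le k$ and of $M'$ if $i\ge k$.
\end{itemize}
\end{defn}

\begin{rmk}
To get $(\mathrm E_3)$, apply the embedded resolution theorem with boundary of \cite{CJS} to the components of $W$ not contained in $D$, and then blow up their strict transform. To get $(\mathrm R_3)$, apply \cite[Theorem 1.1]{CP} to the blow-up of $I$, and then use $(\mathrm E_3)$. The statement $(\mathrm F_n)$ is modeled on \cite[Theorem 0.1.1]{AKMW}, with a boundary on $V$ allowed. The case $n=2$ is the classical factorization theorem for surfaces.
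\end{rmk}

Let $S$ be an integral scheme, let $U\subset S$ be a non-empty open subset, and put $\Sigma=S\setminus U$. For an $S$-scheme $T$, we denote by $T_\Sigma$ the set-theoretic preimage of $\Sigma$. A subset is \emph{vertical} if it lies in $T_\Sigma$. A \emph{vertical blow-up} of $T$ is a $T_U$-admissible one.

\begin{defn}\label{def-ext}
Let $(M,D)$ be an snc pair that is proper over $U$. A \emph{partial extension} of $(M,D)$ is an snc pair $(T,B)$ of finite type over $S$, not necessarily separated, such that $T_U=M$, the set $T_\Sigma$ is a union of components of $B$, and $B=\ov D\cup T_\Sigma$. It is an \emph{extension} if $T$ is proper over $S$.

If the closure $\Gamma$ of a center $C$ of $(M,D)$ is a center of $(T,B)$, we say that $T$ is a (partial) extension \emph{along $\Gamma$}.
\end{defn}

The boundary $B$ is determined by $D$, so we usually omit it. If $T$ is a partial extension along $\Gamma$, then $\Gamma$ is a partial extension of $(C,D_C)$. Moreover, the closure of $D_k\cap C$ in $\Gamma$ is regular for each component $D_k\not\supset C$ of $D$. Both assertions are visible in coordinates.

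The statement that we prove by induction is the following one.
\begin{itemize}
\item[$(\mathrm{Ext}_n)$] For $\dim S\le n$ and any $U$, every resolution of $U$ has an extension.
\end{itemize}

\begin{setup}\label{setup}
In Sections~\ref{sec-tubes}--\ref{sec-moves} we assume $(\mathrm{Ext}_{d-1})$ and $(\mathrm F_{d-1})$. We fix $U\subset S$ as above with $\dim S\le d$, and an snc pair $(M,D)$ that is proper and birational over $U$.
\end{setup}

An integral scheme of finite type and birational over $S$ has dimension at most $d$. So our two assumptions apply to the closures of all centers.

\section{Tubes Around Horizontal Centers}\label{sec-tubes}

Let $C$ be a center of $(M,D)$ of codimension $c$, with conormal bundle $\NN_C$. Each component $D_k\supset C$ of $D$ defines a line bundle $\LL_{k,C}\subset\NN_C$. The sum of these line bundles is direct, and the quotient $\QQ_C$ of $\NN_C$ by it is a vector bundle. If $C$ is a component of $D$, then $\QQ_C=0$.

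\begin{lemma}\label{core}
Let $Y$ be an integral $S$-scheme of finite type, not necessarily separated, with $Y_U=M$. Suppose that $Y_\Sigma$ is the zero locus of an invertible ideal $J$, and that the closure $\Gamma$ of $C$ has the following properties:
\begin{enumerate}
\item $\Gamma$ is a partial extension of $(C,D_C)$.
\item The closure of $D_k\cap C$ in $\Gamma$ is regular for each component $D_k\not\supset C$.
\item $\QQ_C$ extends to a vector bundle on $\Gamma$.
\end{enumerate}
Then $(M,D)$ has a partial extension along $\Gamma$.
\end{lemma}

\begin{proof}
\emph{Step 1. Choice of a lattice.} Each $\LL_{k,C}$ extends to a line bundle $\LL_k$, since $\Gamma$ is regular. After twisting the $\LL_k$ by a negative power of $J$, the class of $\NN_C$ as an extension of $\QQ_C$ by $\bigoplus\LL_{k,C}$ extends over $\Gamma$. So $\NN_C$ extends to a vector bundle $\NN$ with sub-bundle $\bigoplus\LL_k$.

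Let $I$ be the ideal of $\Gamma$, and let $\rho$ be the natural map from $I$ to the direct image of $\NN_C$. After twisting by a power of $J$, we may assume that $\NN\subset\rho(I)$. Put
\[
I_1=\rho^{-1}(\NN),\qquad I_0=\ker\rho ,
\]
and let $K_k$ be the ideal of $\ov{D_k}$. Over $U$ we have $I_1=I$ and $I_0=I^2$. Hence there is an integer $a$ such that:
\begin{itemize}
\item $J^aI\subset I_1$ and $J^aI_0\subset I_1^2$.
\item $\rho(K_k)\supset J^a\LL_k$ if $D_k\supset C$.
\item $K_k\OO_\Gamma$ contains $J^a$ times the ideal of $\ov{D_k\cap C}$ if $D_k\not\supset C$.
\end{itemize}

\emph{Step 2. The dilatation is regular along $\Gamma$.} Take $n>2a$, and let $T$ be the relative spectrum of the algebra $\OO_Y[I_1J^{-n}]$, formed inside the function field. Then $T_U=M$. Let $j$ be a local generator of $J$, and let $I'\subset\OO_T$ be the ideal generated by $I_1/j^n$. By Step 1,
\begin{equation}\label{eq-small}
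I\subset j^{\,n-a}I',\qquad I_0\subset j^{\,2n-a}I'^2 .
\end{equation}
The first inclusion shows that $\OO_T/I'=\OO_\Gamma$. So the closure of $C$ in $T$ is again $\Gamma$.

The second inclusion shows that the surjection $I_1J^{-n}\to I'/I'^2$ factors through $\NN J^{-n}$. Fix $z\in\Gamma_\Sigma$, and lift a basis of $\NN_z$ to $f_1,\dots,f_c\in I_1$. We choose the basis so that it contains a generator of each $\LL_k$, and we denote the lift of that generator by $f_k$. The elements $f_i/j^n$ generate the height $c$ prime ideal $I'_z$, and the quotient by this ideal is regular. Therefore $\OO_{T,z}$ is regular. The $f_i/j^n$, together with arbitrary lifts of a regular system of parameters of $\OO_{\Gamma,z}$, form a regular system of parameters.

\emph{Step 3. The boundary.} By (1) we can write $j=u\prod x_i^{e_i}+h$, where $u$ is a unit, $h\in I$, and the $x_i$ lift the equations of the vertical components of $\Gamma$ at $z$. By \eqref{eq-small}, $h\in jI'$. So $j$ is a unit multiple of $\prod x_i^{e_i}$ in $\OO_{T,z}$.

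Suppose that $D_k\supset C$. There is $g\in K_k$ with $g-j^af_k\in I_0$. By \eqref{eq-small}, the function $g/j^{a+n}$ is regular at $z$ and congruent to $f_k/j^n$ modulo $I'^2$. It vanishes on $D_k$, so it is a local equation of $\ov{D_k}$, and it can replace $f_k/j^n$ in our system of parameters.

Suppose that $D_k\not\supset C$, and let $y$ lift a local equation of $\ov{D_k\cap C}$. There is $g\in K_k$ with $g-j^ay\in I$. Then $g/j^a\in y+I'$ vanishes on $D_k$. If $y$ is a unit, then $\ov{D_k}$ does not pass through $z$ in $T$. Otherwise $y$ restricts to a single boundary parameter of $\Gamma$ by (2), and $g/j^a$ is a local equation of $\ov{D_k}$ lifting that parameter.

Thus $(T,\ov D\cup T_\Sigma)$ is an snc pair at all points of $\Gamma$, with $\Gamma$ as a center. By excellence, the set of points where it is not snc is closed. This set is vertical, and we delete it.
\end{proof}

\begin{prop}\label{exist}
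For every center $C$ of $(M,D)$, there are an extension $\Gamma$ of $(C,D_C)$ and a partial extension of $(M,D)$ along $\Gamma$.
\end{prop}

\begin{proof}
By Nagata's theorem there is an integral proper $S$-scheme $Y$ with $Y_U=M$. After blowing up the preimage of $\Sigma$, the set $Y_\Sigma$ is the support of a Cartier divisor. Let $\Gamma_0$ be the closure of $C$. Every vertical blow-up of $\Gamma_0$ is induced by a vertical blow-up of $Y$. So it is enough to find a vertical blow-up $\Gamma\to\Gamma_0$ that satisfies the conditions of Lemma~\ref{core}. By flattening, we may assume that $\QQ_C$ already extends to a vector bundle on $\Gamma_0$.

By $(\mathrm{Ext}_{d-1})$ there is an extension $\Gamma'$ of $(C,D_C)$ that maps to $\Gamma_0$. It need not be a blow-up of $\Gamma_0$, and we correct this as follows. Let $\Gamma_1$ be a vertical blow-up of both $\Gamma_0$ and $\Gamma'$. Use $(\mathrm{Ext}_{d-1})$ again to get an extension $\Gamma''$ that maps to $\Gamma_1$. The middle term of a factorization between $\Gamma'$ and $\Gamma''$ is an extension $\Gamma$ that is a vertical blow-up of $\Gamma'$ and maps to $\Gamma_1$. By Facts~\ref{facts}, it is a vertical blow-up of $\Gamma_1$, and hence of $\Gamma_0$.

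It remains to arrange (2). Two distinct components of $D_k\cap C$ are disjoint, so their closures meet in a union of vertical centers. Blowing up these centers separates the two closures, and we do this for each such pair.
\end{proof}

For the rest of this section, $C$ is a component of $D$.

\begin{defn}\label{def-tube}
Let $T$ be a partial extension of $(M,D)$, let $Z\subset T$ be the closure of $C$, and let $\Delta$ be an effective divisor on $Z$ with support $Z_\Sigma$. Near a point of $Z_\Sigma$, let $f$ be an equation of $Z$. Let $x^a=\prod x_i^{a_i}$ be the monomial in the equations of the vertical components of $T$ that cuts out $\Delta$ on $Z$. The \emph{tube} $T(\Delta)$ is obtained by gluing $M$ and the schemes $\Spec\OO_T[f/x^a]$.
\end{defn}

The tube is again a partial extension along $Z$, in which $Z$ has the equation $f/x^a$. If $\NN$ is the conormal bundle of $Z$ in $T$, then its conormal bundle in $T(\Delta)$ is $\NN(\Delta)$. The vertical part of $T(\Delta)$ is an $\mathbf A^1$-bundle over $Z_\Sigma$.

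\begin{lemma}\label{open}
If $Y$ is an extension along $Z$, then each tube $Y(\Delta)$ is an open subscheme of another extension along $Z$.
\end{lemma}

\begin{proof}
An irreducible component of $Z_\Sigma$ is a vertical center of $Y$, with local ideal $(f,x_i)$. Blowing it up does not change the closure of $C$, which lies in the charts $\OO_Y[f/x_i]$. Blow up each component as many times as it occurs in $\Delta$.
\end{proof}

The next statement says that a thin tube does not depend on the ambient model.

\begin{prop}\label{unique}
Let $T$ and $T'$ be partial extensions of $(M,D)$ along the same $Z$, with conormal bundles $\NN$ and $\NN'$. Suppose that all coefficients of $\Delta$ and $\Delta'$ are sufficiently large, and that $\NN(\Delta)=\NN'(\Delta')$ as extensions of $\NN_C$. Then the identity of $M$ extends to an isomorphism $T(\Delta)\cong T'(\Delta')$ that commutes with the projections of the vertical parts to $Z_\Sigma$.
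\end{prop}

\begin{proof}
Fix $z\in Z_\Sigma$ and put $R=\OO_{T,z}$. We use $f,x_i,a$ as in Definition~\ref{def-tube}, and $f',x_i',a'$ for $T'$. The difference $a-a'$ is determined by $\NN$ and $\NN'$. Put
\[
\xi=\prod x_i,\qquad R_\Delta=\bigl(1+\xi R[f/x^a]\bigr)^{-1}R[f/x^a].
\]
The local rings of $T(\Delta)$ at the points over $z$ are localizations of $R_\Delta$, and $\xi$ lies in the Jacobson radical of $R_\Delta$.

Let $g$ be a rational function that is regular at every point of $C$ specializing to $z$, and whose restriction to $Z$ lies in $\OO_{Z,z}$. Choose a lift $\tilde g\in R$ of this restriction. We claim that
\begin{equation}\label{eq-claim}
g\in\tilde g+\xi R_\Delta\quad\text{when $\Delta$ is large.}
\end{equation}
Indeed, the zero locus of the ideal $\{b\in R: bg\in R\}$ meets $V(f)$ only inside $V(\xi)$. So this ideal contains an element $b=\xi^m+fh$ with $h\in R$. The function $b(g-\tilde g)$ lies in $R$ and vanishes on $Z$, hence it lies in $fR$. If all $a_i>m$, then $f\in\xi^{m+1}R_\Delta$, and $b$ is a unit multiple of $\xi^m$ in $R_\Delta$. This proves \eqref{eq-claim}. In particular, $g$ is a unit of $R_\Delta$ if it restricts to a unit of $\OO_{Z,z}$.

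Choose an affine neighborhood of $z$ in $T'$ lying over an affine open subset of $S$. We apply \eqref{eq-claim} to finitely many functions: algebra generators of this neighborhood, the quotients $x_i'/x_i$, and $x^{a-a'}f'/f$. The functions of the last two kinds restrict to units of $\OO_{Z,z}$, so they are units of $R_\Delta$. Hence $f'/x'^{a'}$ is a unit multiple of $f/x^a$. It follows that the birational map $T(\Delta)\dashrightarrow T'(\Delta')$ is defined along the whole fiber over $z$, and sends it into the fiber over $z$.

The same functions and the same denominators $b$ work for all points near $z$. So one bound on $\Delta$ works on all of $Z_\Sigma$. The local morphisms glue, because they are the identity on $M$, they commute with the projections to $Z_\Sigma$, and each fiber of the projection lies in an affine chart. Exchanging $T$ and $T'$ gives the inverse morphism.
\end{proof}

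\begin{cor}\label{transport}
Let $Z'\to Z$ be a morphism of extensions of $(C,D_C)$. If $(M,D)$ has a partial extension $T$ along $Z$, then it has one along $Z'$.
\end{cor}

\begin{proof}
We first show that $Z'$ is locally a vertical blow-up of $Z$. Let $z'\in Z'_\Sigma$ lie over $z$, and let $\xi$ be an equation of $Z_\Sigma$ at $z$. The ring $\OO_{Z',z'}$ is a localization of $\OO_{Z,z}[a_1/b_1,\dots,a_r/b_r]$, where $a_i$ and $b_i$ are coprime in the factorial ring $\OO_{Z,z}$. A non-vertical prime divisor through $z'$ is also a prime divisor of $Z$ through $z$. If $b_i$ vanished on it, so would $a_i$, which is impossible. Hence $b_i$ divides some $\xi^m$ in $\OO_{Z',z'}$. Extend the ideals $(a_i,b_i,\xi^m)$ to ideals of $\OO_Z$ with vertical zero locus. The blow-up of their product is isomorphic to $Z'$ near $z'$.

So $Z'$ is covered by finitely many open subsets $V_\alpha\supset C$, each of which is open in a vertical blow-up $Z_\alpha$ of $Z$. Lift $Z_\alpha\to Z$ to a vertical blow-up of $T$, and delete $Z_\alpha\setminus V_\alpha$ from it. Lemma~\ref{core} applies to the result. Indeed, condition (2) holds because the components of $D_k\cap C$ have disjoint closures already in $Z$, and condition (3) is empty. We obtain partial extensions $T_\alpha$ along $V_\alpha$.

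Extend $\NN_C$ to a line bundle on $Z'$, and twist it by a large multiple of $Z'_\Sigma$. Its restriction to $V_\alpha$ is then the conormal bundle of a tube $T_\alpha(\Delta_\alpha)$ with $\Delta_\alpha$ large. By Proposition~\ref{unique} these tubes agree over the $V_\alpha\cap V_\beta$, so they glue.
\end{proof}

\section{Changing the Closure of a Boundary Component}

\begin{prop}\label{change}
Let $C$ be a component of $D$, and let $Z'$ be an extension of $(C,D_C)$. Suppose that $(M,D)$ has an extension, and that it has a partial extension along $Z'$. Then it has an extension along $Z'$.
\end{prop}

\begin{proof}
\emph{Step 1. Reduction to a single blow-up.} Let $Y$ be an extension of $(M,D)$, and let $Z\subset Y$ be the closure of $C$. Apply $(\mathrm F_{d-1})$ to $Z$ and $Z'$, with $V=C$. Each term of the factorization is an extension of $(C,D_C)$ that maps to $Z$ or to $Z'$. By Corollary~\ref{transport}, there is a partial extension along each of them. So we may assume that one of $Z,Z'$ is the blow-up of the other in a vertical center $A$.

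If $Z'$ is the blow-up of $Z$, then $A$ is also a center of $Y$, and the blow-up of $Y$ in $A$ is the required extension. From now on $Z$ is the blow-up of $Z'$ in $A$.

\emph{Step 2. A neighborhood of $Z$ can be blown down.} Let $T'$ be a partial extension along $Z'$, and let $T_0=T'(\Delta)$ be a tube. Denote by $\widetilde A\subset T_0$ the preimage of $A$ under the $\mathbf A^1$-bundle $(T_0)_\Sigma\to Z'_\Sigma$. Choose a component $F$ of $Z'_\Sigma$ that contains $A$. Near a point of $A$ there are coordinates on $T_0$, adapted to the boundary, in which
\[
Z'=V(w),\qquad F=V(w,x),\qquad \widetilde A=V(x,y_1,\dots,y_r).
\]
Let $T_1\to T_0$ be the blow-up in $\widetilde A$. Since $\widetilde A$ is transversal to $Z'$, the preimage of $Z'$ is its blow-up in $A$, that is, $Z$. Thus $T_1$ is a partial extension along $Z$.

Enlarging $\Delta$ divides $w$ by a vertical monomial and does not affect the equations of $\widetilde A$. So it replaces $T_1$ by a tube of $T_1$. By Proposition~\ref{unique}, $T_1$ is a tube of $Y$ once $\Delta$ is large. By Lemma~\ref{open} we may assume that $T_1$ is an open subscheme of $Y$.

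\emph{Step 3. Surgery.} We cannot simply replace $T_1$ by $T_0$, because the exceptional divisor over $\widetilde A$ is not proper and continues into the rest of $Y$. Instead we move $\widetilde A$ off $Z'$ before blowing it up.

Blow up $T_0$ in $F$. This does not change the closure $Z'$ of $C$, and this closure misses the chart with coordinate $x/w$. The strict transform of $\widetilde A$ lies in that chart, where it is the center $V(x/w,y_1,\dots,y_r)$. Let $T_2$ be the result of blowing up this strict transform as well.

Both blow-ups are vertical and the second center is disjoint from $Z'$. So $T_2$ is a partial extension along $Z'$. Over $T_0\setminus Z'$, both $T_1$ and $T_2$ are the blow-up in $\widetilde A$. By Lemma~\ref{surgery}, gluing $T_2$ to $Y\setminus Z$ gives a proper $S$-scheme. It is an extension along $Z'$.
\end{proof}

\section{Extension Across Blow-Downs and Blow-Ups}\label{sec-moves}

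In this section $(M',D')$ is the blow-up of $(M,D)$ in a center $C$.

\begin{thm}\label{down}
If $(M',D')$ has an extension, then $(M,D)$ has an extension in which the closure of $C$ is a center.
\end{thm}

\begin{proof}
If $C$ is a divisor there is nothing to prove. Otherwise, Proposition~\ref{exist} gives an extension $\Gamma$ of $(C,D_C)$ and a partial extension $T$ of $(M,D)$ along $\Gamma$. Let $I$ be the ideal of $\Gamma$, and let $J$ be the ideal of the reduced divisor $T_\Sigma$. For $n\ge1$ put
\[
T_0=\Spec\OO_T[IJ^{-n}].
\]
If $f_1,\dots,f_c$ are adapted coordinates defining $\Gamma$ and $j$ generates $J$, this replaces each $f_i$ by $f_i/j^n$. So $T_0$ is again a partial extension along $\Gamma$.

Let $\widetilde T$ and $T_1$ be the blow-ups of $T$ and $T_0$ in $\Gamma$. The exceptional divisor $E$ of $\widetilde T$ is a projective bundle over $\Gamma$, so it is proper over $S$. The scheme $\widetilde T$ is a partial extension of $(M',D')$ along $E$. The equality of charts
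\[
\OO_T\Bigl[\frac{f_1}{j^n},\dots,\frac{f_c}{j^n}\Bigr]\Bigl[\frac{f_1}{f_i},\dots,\frac{f_c}{f_i}\Bigr]
=\OO_T\Bigl[\frac{f_1}{f_i},\dots,\frac{f_c}{f_i}\Bigr]\Bigl[\frac{f_i}{j^n}\Bigr]
\]
shows that $T_1$ is the tube $\widetilde T(nE_\Sigma)$.

By Proposition~\ref{change}, $(M',D')$ has an extension $Y$ along $E$. By Proposition~\ref{unique} and Lemma~\ref{open}, we may take $n$ large and assume that $T_1$ is open in $Y$. The morphism $T_1\to T_0$ is proper, the preimage of $\Gamma$ is $E$, and $T_1\setminus E=T_0\setminus\Gamma$. By Lemma~\ref{surgery} with $T_2=T_0$, gluing $T_0$ to $Y\setminus E$ gives a proper $S$-scheme. Its restriction to $U$ is $M$, and it is an extension along $\Gamma$.
\end{proof}

\begin{thm}\label{up}
If $C\subset D$ and $(M,D)$ has an extension, then $(M',D')$ has an extension.
\end{thm}

\begin{proof}
Choose a component $H$ of $D$ that contains $C$. We may assume that $C\ne H$, so that $C$ is a center of $(H,D_H)$. Let $Z$ be the closure of $H$ in an extension of $(M,D)$.

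We work for a moment with $H\subset Z$ in the role of $U\subset S$. The blow-up of $(H,D_H)$ in $C$ is a resolution of $H$. It extends over $Z$ by $(\mathrm{Ext}_{d-1})$. By Theorem~\ref{down}, there is an extension $Z'\to Z$ of $(H,D_H)$ in which the closure $\Gamma$ of $C$ is a center.

We return to $S$. By Corollary~\ref{transport} and Proposition~\ref{change}, $(M,D)$ has an extension $Y$ along $Z'$. The boundary of $Z'$ is the trace of the other boundary components of $Y$. Hence $\Gamma$ is a center of $Y$, and the blow-up of $Y$ in $\Gamma$ extends $(M',D')$.
\end{proof}

\section{The Extension Theorem}

\begin{prop}\label{local}
Assume $(\mathrm{Ext}_{d-1})$, $(\mathrm E_{d-1})$ and $(\mathrm F_{d-1})$. Let $S$ be a resolvable local scheme with $1\le\dim S\le d$, and let $U$ be its punctured spectrum. Then every resolution $(M,D)$ of $U$ has an extension.
\end{prop}

\begin{proof}
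Let $I$ be the product of the maximal ideal and the ideal of the closure of the image of $D$. Choose a resolution $(Y,B)$ of $S$ on which $I$ is invertible with zero locus in $B$. Each factor of $I$ is then invertible. So the closed fiber of $Y$ is a union of components of $B$, and $Y$ is an extension of $(Y_U,B_U)$.

The open subset $V=Y\setminus B$ of $U$ misses the image of $D$. So $M\to U$ is an isomorphism over $V$. Since $\dim U\le d-1$, we can apply $(\mathrm E_{d-1})$ to the subset $M\setminus V$. We get a sequence of blow-ups $(M^*,D^*)\to(M,D)$ with $D^*=M^*\setminus V$.

Now apply $(\mathrm F_{d-1})$ to $(Y_U,B_U)$ and $(M^*,D^*)$. Every pair in the factorization has the complement of $V$ as its boundary. In particular, all the centers lie in the boundary. By Theorems~\ref{down} and \ref{up}, the existence of an extension passes from $(Y_U,B_U)$ along the chain to $(M^*,D^*)$. By Theorem~\ref{down}, which allows arbitrary centers, it then descends to $(M,D)$.
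\end{proof}

\begin{thm}\label{global}
Assume $(\mathrm R_{d-1})$, $(\mathrm E_{d-1})$ and $(\mathrm F_{d-1})$. Let $X$ be an integral scheme of dimension at most $d$ whose local rings are resolvable. Then every resolution of a non-empty open subset $U_0\subset X$ has an extension over $X$.
\end{thm}

\begin{proof}
We use induction on $d$, the case $d=0$ being trivial. By $(\mathrm R_{d-1})$ and the induction hypothesis, $(\mathrm{Ext}_{d-1})$ holds.

Let $U\supset U_0$ be a maximal open subset over which the given resolution has an extension $(M,D)$. Then $(M,D)$ is a resolution of $U$. Suppose that $U\neq X$, and let $x$ be a generic point of $X\setminus U$. The preimage of $U$ in $\Spec\OO_{X,x}$ is the punctured spectrum. By Proposition~\ref{local}, the restriction of $(M,D)$ to it extends over $\Spec\OO_{X,x}$.

Spread this extension out to a proper scheme with a divisor over an open neighborhood $W$ of $x$. Since the snc locus is open and the scheme is proper over $W$, we can shrink $W$ so that we get an snc pair. Shrinking $W$ further, we may assume that this pair agrees with $(M,D)$ over $W\cap U$, and that the preimage of $W\setminus U$ is a union of boundary components. Gluing gives an extension over $U\cup W$, which contradicts the maximality of $U$.
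\end{proof}

\begin{lemma}\label{dominate}
Let $X'\to X$ be a proper birational morphism of integral schemes, and let $x'\mapsto x$. If $\OO_{X,x}$ is resolvable, then so is $\OO_{X',x'}$.
\end{lemma}

\begin{proof}
Write $\OO_{X',x'}$ as a localization of $\OO_{X,x}[a_1/b,\dots,a_r/b]$. A non-zero ideal of it is generated by elements $c_1/b^m,\dots,c_s/b^m$ with $c_i\in\OO_{X,x}$. Take a resolution of $\OO_{X,x}$ for the ideal $(b)\,(b,a_1,\dots,a_r)\,(c_1,\dots,c_s)$. It maps properly to the blow-up of $(b,a_1,\dots,a_r)$, which has $\OO_{X',x'}$ as a local ring. Its base change to this local ring is the required resolution.
\end{proof}

\begin{cor}\label{equiv}
In the situation of Theorem~\ref{global}, the scheme $X$ is resolvable. Moreover, let $Z\subsetneq X$ be closed, and let $U_0$ be the open set on which $(X,Z)$ is an snc pair. Then there is a resolution $(Y,B)$ of $X$ that is an isomorphism over $U_0$, and for which $B$ is the preimage of $Z\cup(X\setminus U_0)$.
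\end{cor}

\begin{proof}
For the second assertion, extend the resolution $(U_0,Z\cap U_0)$ of $U_0$. For the first, let $X'$ be the blow-up of a non-zero ideal $I$. Its local rings are resolvable by Lemma~\ref{dominate}. Apply Theorem~\ref{global} to $X'$ and its open subset $X_{\mathrm{reg}}\setminus V(I)$, with empty boundary.
\end{proof}

\begin{cor}\label{dvr}
In the situation of Theorem~\ref{global}, suppose that $X$ is flat and of finite type over a discrete valuation ring with fraction field $K$, and that $X_K$ is smooth. Then there is a proper morphism $Y\to X$ such that $Y_K=X_K$, the scheme $Y$ is regular and integral, and its reduced special fiber is an snc divisor.
\end{cor}

\begin{proof}
Extend the resolution $(X_K,\varnothing)$ of the open subset $X_K$.
\end{proof}

Local rings of a resolvable scheme are resolvable, so this proves Corollary~\ref{intro-3}.

\section{Patching of Local Uniformizations}\label{sec-patch}

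We say that \emph{local uniformization holds in dimension at most $d$} if the following is true for every integral $X$ with $\dim X\le d$: each valuation ring of its function field that has a center on $X$ has a regular center on some proper birational model of $X$.

\begin{thm}\label{patching}
Assume $(\mathrm E_{d-1})$ and $(\mathrm F_{d-1})$. The following are equivalent.
\begin{enumerate}
\item Local uniformization holds in dimension at most $d$, and regular local schemes of dimension at most $d$ are resolvable.
\item $(\mathrm R_d)$ holds.
\item $(\mathrm{Ext}_d)$ holds.
\end{enumerate}
\end{thm}

\begin{proof}
It is clear that (2) implies (1). Theorem~\ref{global} shows that (2) implies (3), and the proof of Corollary~\ref{equiv} shows that (3) implies (2).

Assume (1). By induction on $d$ we have $(\mathrm R_{d-1})$. Let $X$ be integral of dimension at most $d$. The regular locus of each model of $X$ is open, and the Riemann--Zariski space of $X$ is quasi-compact. So there are finitely many proper birational models $X_1,\dots,X_r$ such that each valuation centered on $X$ has a regular center on one of them. Let $X'$ be a proper birational model that dominates all the $X_i$.

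Every point of $X'$ is the center of a valuation, so it maps to a regular point of some $X_i$. By (1) and Lemma~\ref{dominate}, all local rings of $X'$ are resolvable. Hence $X'$ is resolvable by Corollary~\ref{equiv}.

Finally, let $I\subset\OO_X$ be a non-zero ideal. Choose a non-zero ideal $I'$ such that $X'\to X$ is an isomorphism outside $V(I')$. A resolution of $X'$ for the ideal $II'\OO_{X'}$ is a resolution of $X$ for $I$.
\end{proof}

\appendix

\section{Blow-Ups and Gluing}\label{app}

\begin{facts}\label{facts}
We use the following standard facts; see \cite[\S5]{RG} and \cite[\S\S1--2]{Con}. Here $V$ is a dense open subset of an integral scheme $X$.
\begin{enumerate}
\item A composition of $V$-admissible blow-ups is a $V$-admissible blow-up.
\item If the blow-up of an ideal $I\subset\OO_X$ factors through a proper birational model $X'\to X$, then it is also the blow-up of $I\OO_{X'}$.
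\item The blow-up of an ideal on a closed subscheme $\Gamma\subset X$ is the strict transform of $\Gamma$ under the blow-up of the preimage of this ideal in $\OO_X$. The two ideals have the same zero locus.
\item Two integral schemes that are proper over a common base and contain $V$ as a dense open subscheme have a common $V$-admissible blow-up.
\item (Flattening) A vector bundle on $V$ extends to a vector bundle on some $V$-admissible blow-up of $X$.
\end{enumerate}
\end{facts}

\begin{lemma}\label{surgery}
Let $Y$ be an integral proper $S$-scheme, let $T_1\subset Y$ be open, and let $Z\subsetneq T_1$ be closed in $Y$. Let
\[
T_1\longrightarrow T_0\longleftarrow T_2
\]
be proper birational morphisms of integral $S$-schemes of finite type, not assumed to be separated over $S$. Suppose that $Z$ is the preimage of a closed subset $Z_0\subset T_0$, and that $T_1$ and $T_2$ coincide over $T_0\setminus Z_0$. Then the scheme $Y'$ obtained by gluing $Y\setminus Z$ and $T_2$ along $T_1\setminus Z$ is proper over $S$.
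\end{lemma}

\begin{proof}
The scheme $Y'$ is integral and of finite type over $S$. By the valuative criterion, it is enough to check that every valuation ring of its function field that has a center on $S$ has exactly one center on $Y'$.

By properness, the centers of such a valuation ring on $T_1$, $T_0$ and $T_2$ correspond bijectively. Let $y$ be its unique center on $Y$.
\begin{itemize}
\item If $y\notin T_1$, there is no center on $T_2$, and $y$ is the only center on $Y'$.
\item If $y\in T_1\setminus Z$, the unique center on $T_2$ is the point glued to $y$.
\item If $y\in Z$, there is no center on $Y\setminus Z$ and exactly one on $T_2$. \qedhere
\end{itemize}
\end{proof}

\end{document}
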